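\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title{Inner amenable groups with solid von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Effros asked whether the von Neumann algebra of an inner amenable icc group has property Gamma, and Vaes gave a counterexample. We show that such a von Neumann algebra can even be non-amenable and solid: all its diffuse subalgebras have an amenable relative commutant. We obtain continuum many non-isomorphic factors of this kind.

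The groups are locally virtually free and their factors have a Cartan subalgebra. Hence, for weakly amenable groups, solidity of the group factor implies neither strong solidity nor the Akemann--Ostrand property. The proof rests on a spectral gap estimate for weighted averaging operators over $\SL_2(\FF_{2^m})$ that is uniform enough to be applied to measurable subequivalence relations.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the amount of commutativity that inner amenability of a group forces on its von Neumann algebra. Let $G$ be a countable group that is \emph{icc}, meaning that its non-trivial conjugacy classes are infinite. Then the group von Neumann algebra $\cL(G)$ is a II$_1$ factor. It has \emph{property Gamma} if it contains an asymptotically central sequence of unitaries of trace zero. The group $G$ is \emph{inner amenable} if $G\setminus\{e\}$ carries a conjugation invariant mean. In 1975 Effros \cite{Effros} proved that property Gamma implies inner amenability, and he asked about the converse. Vaes \cite{Vaes} constructed a counterexample, and a finitely generated one was found very recently \cite{FinGen}.

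A much stronger way to rule out commutativity is Ozawa's notion of solidity \cite{OzawaSolid}. A II$_1$ factor $M$ is \emph{solid} if $Q'\cap M$ is amenable for every diffuse von Neumann subalgebra $Q\subseteq M$. In that case every non-amenable subfactor of $M$ is prime and fails property Gamma. Ozawa proved that $\cL(G)$ is solid when $G$ is exact and has the Akemann--Ostrand property. This applies to all biexact groups \cite[Chapter 15]{BO}. Solid group factors outside the biexact class, including ones that come from non-exact groups, were recently obtained in \cite{Beyond}.

\vspace{0.3cm}

For a non-amenable icc group there are thus two standard reasons for the absence of property Gamma: the group is not inner amenable, or its factor is solid. This leaves the following weak form of Effros' question.
\begin{quote}
\emph{If $G$ is a non-amenable, inner amenable icc group, must $\cL(G)$ at least fail to be solid?}
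\end{quote}
The known results point to a positive answer. Vaes' group contains an infinite subgroup that commutes with a non-abelian free group, so its factor is not solid. Ding, Kunnawalkam Elayavalli and Peterson \cite{DKP} proved that for $G$ as in the question, $\cL(G)$ does not embed in a free group factor. By \cite{DP} it does not embed in any biexact II$_1$ factor. As far as we know the question itself has been open. We answer it in the negative.

\begin{theorem}\label{Thm=Main}
There is a countable non-amenable icc group $G$ such that:
\begin{enumerate}
\item $G$ is inner amenable;
\item $\cL(G)$ is solid;
\item every finitely generated subgroup of $G$ is virtually free;
\item $\cL(G)$ has a Cartan subalgebra.
\end{enumerate}
There are continuum many such groups with pairwise non-isomorphic von Neumann algebras.
\end{theorem}

The same groups settle a second question. A II$_1$ factor is \emph{strongly solid} if the normalizer of each diffuse amenable subalgebra generates an amenable algebra. Factors of weakly amenable biexact groups are strongly solid \cite{CS}, \cite{PV}. Accordingly, the familiar groups whose factors are solid but not strongly solid, such as $\mathbb{Z}^2\rtimes\SL_2(\mathbb{Z})$, are not weakly amenable. One may ask if solidity of $\cL(G)$ can replace biexactness in this theorem. It cannot.

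\begin{corollary}\label{Cor=Main}
The groups in Theorem \ref{Thm=Main} are exact, have the Haagerup property and are weakly amenable with constant $1$. Their factors are solid but not strongly solid. The groups do not have the Akemann--Ostrand property and are not properly proximal.
\end{corollary}

\vspace{0.3cm}

Our groups are explicit semidirect products
\[
G=A\rtimes\Gamma,\qquad A=\bigoplus_n \FF_{q_n}^2 .
\]
Here $\Gamma\subseteq\SL_2(\FF_2[t])$ is free of infinite rank and the $q_n$ are rapidly increasing powers of $2$. Each generator of $\Gamma$ acts on all but finitely many summands by reduction modulo an irreducible polynomial. The use of finite modules whose reciprocal sizes are summable is taken from Vaes \cite{Vaes}, who credits an example of Schmidt. Vaes controls the elements that almost commute with one fixed subgroup with property (T). For solidity we have to control the commutants of all non-amenable subalgebras. As in \cite{OzawaKurosh} and \cite{CI}, this reduces to a statement about orbit equivalence relations.

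\begin{theorem}\label{Thm=IntroErgodic}
The dual action $\Gamma\acts\widehat A$ is solidly ergodic: every subequivalence relation of its orbit relation with a non-atomic ergodic decomposition is hyperfinite.
\end{theorem}

Solid ergodicity was proved for Bernoulli actions by Chifan and Ioana \cite{CI} and for a class of Gaussian actions by Boutonnet \cite{Boutonnet}. Those actions are mixing, whereas ours is profinite on each finitely generated subgroup of $\Gamma$.

Let us describe the proof. A subrelation that is not hyperfinite carries a symmetric random walk whose spectral radius along the orbits is less than some $r<1$. The transition probabilities are only measurable. We approximate them by locally constant ones, keeping both the bound $r$ and the step length $L$. We then show that the approximating operator on $L_2$ has \emph{essential} norm at most $\kappa<1$, where $\kappa$ depends on $r$ and $L$ but not on the approximation. A non-atomic ergodic decomposition would give a weakly null sequence of uniformly bounded invariant functions, and this contradicts the bound.

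The estimate for $\kappa$ uses the method of Bourgain and Gamburd \cite{BG}. A bounded convolution power has small Hilbert--Schmidt norm, and one concludes by high multiplicity as in \cite{SX}. Proposition \ref{Prop=BG} and Lemma \ref{Lem=Escape} are variants of their arguments, which we prove in the form that we need. The method was applied to weighted transfer operators in \cite{BGS}, and to spectral gap modulo a finite dimensional subspace in \cite{BIS}.

\vspace{0.3cm}

\noindent{\bf Structure of the paper.} Section \ref{Sect=Prelim} states the results that we quote. Section \ref{Sect=Gap} proves the uniform spectral gap and Section \ref{Sect=Approx} the approximation result. In Section \ref{Sect=Groups} we construct the groups and prove solidity. Section \ref{Sect=NonIso} distinguishes their factors and completes the proofs of Theorem \ref{Thm=Main} and Corollary \ref{Cor=Main}. Two remaining problems are stated in Section \ref{Sect=Problems}.

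\section{Preliminaries}\label{Sect=Prelim}

Throughout, $\FF_q$ is the field with $q$ elements and pmp stands for probability measure preserving. The Schatten $p$-norm is denoted by $\|\cdot\|_{\cS_p}$.

\subsection{Von Neumann algebras}
Let $B\subseteq M$ be tracial von Neumann algebras, let $z\in M$ be a projection and let $Q\subseteq zMz$ be a von Neumann subalgebra. Following Popa \cite{Popa} we write $Q\prec_M B$ if there are projections $p\in Q$ and $f\in B$, a unital normal $*$-homomorphism $\varphi:pQp\to fBf$ and a non-zero partial isometry $v\in pMf$ with $xv=v\varphi(x)$ for all $x\in pQp$.

The next theorem is a special case of \cite[Theorem 1.4]{PV}, since free groups are weakly amenable and biexact. For relative commutants the result goes back to \cite{OzawaKurosh}.

\begin{theorem}[See \cite{PV}]\label{Thm=PV}
Let $\Gamma\acts(X,\mu)$ be a pmp action of a countable free group. Put $B=L_\infty(X)$ and $M=B\rtimes\Gamma$. If $Q\subseteq zMz$ is an abelian von Neumann subalgebra and $Q'\cap zMz$ is not amenable, then $Q\prec_M B$.
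\end{theorem}

A group $G$ has the \emph{Akemann--Ostrand property} if $a\otimes b\mapsto ab$ defines a continuous map from $C^*_\lambda(G)\otimes_{\min}C^*_\rho(G)$ to the Calkin algebra of $\ell_2(G)$. Here $\lambda$ and $\rho$ are the left and right regular representations. See \cite{BO} for approximation properties and \cite{BIP} for proper proximality.

\subsection{Equivalence relations}
Hyperfiniteness is always understood up to null sets. For countable pmp equivalence relations it is equivalent to amenability of the associated von Neumann algebra, and it passes to subrelations and to increasing unions \cite{CFW}.

Let $\Gamma\acts(X,\mu)$ be an essentially free pmp action. For a Borel map $\theta:X\to[0,1]$ put
\[
\cR_\theta=\{(x,\gamma x): x\in X,\ \gamma\in\Gamma,\ \theta(\gamma x)=\theta(x)\}.
\]
The action is \emph{solidly ergodic} if $\cR_\theta$ is hyperfinite whenever $\theta_*\mu$ has no atoms. Comparing Fourier coefficients shows that the commutant of $\theta$ in $L_\infty(X)\rtimes\Gamma$ is $\cL(\cR_\theta)$. Every diffuse subalgebra of $L_\infty(X)$ is generated by some $\theta$ with non-atomic distribution. So for a solidly ergodic action, these subalgebras have an amenable relative commutant (see also \cite{CI}).

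\begin{theorem}[Kaimanovich \cite{Kaimanovich}]\label{Thm=Kai}
Let $\cG$ be a Borel graph of bounded degree on a standard probability space $(X,\mu)$. Suppose that its connectedness relation is pmp and not hyperfinite. Then there are $\varepsilon>0$ and a Borel set $E$ with $\mu(E)>0$ such that each finite set $F\subseteq E$ is joined to $E\setminus F$ by at least $\varepsilon|F|$ edges.
\end{theorem}

\subsection{The groups $\SL_2(\FF_q)$}
In this paper $q=2^m$ with $m$ an odd prime. Then $\SL_2(\FF_q)$ is simple of order $q^3-q$. By Dickson's classification \cite[II.8.27]{Huppert}, a proper subgroup lies in a Borel subgroup, a dihedral group or a copy of $\SL_2(\FF_2)$. Hence all proper subgroups are metabelian. Non-trivial irreducible representations have dimension at least $q-1$, and therefore proper subgroups have index at least $q$.

A \emph{$K$-approximate subgroup} is a finite symmetric set $P$ containing the identity such that $P^2$ is covered by at most $K$ left translates of $P$. It satisfies $|P^3|\le K^2|P|$. We need the product theorem, first proved over prime fields by Helfgott \cite{Helfgott}, and the weighted Balog--Szemer\'edi--Gowers lemma. Norms of measures are taken with respect to counting measure.

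\begin{theorem}[See \cite{BGT}, \cite{PS}]\label{Thm=Product}
There are absolute constants $c_0,\varepsilon_0>0$ such that every generating set $P$ of $\SL_2(\FF_q)$ satisfies $P^3=\SL_2(\FF_q)$ or $|P^3|\ge c_0|P|^{1+\varepsilon_0}$.
\end{theorem}

\begin{theorem}[See \cite{BG} and {\cite[Chapter 4]{Tao}}]\label{Thm=BSG}
There is an absolute constant $C$ with the following property. Let $K\ge2$ and let $\zeta$ be a symmetric probability measure on a finite group with $\|\zeta*\zeta\|_2>K^{-1}\|\zeta\|_2$. Then there are a $K^C$-approximate subgroup $P$ and a group element $g$ such that $|P|\le K^C\|\zeta\|_2^{-2}$ and $\zeta(gP)\ge K^{-C}$.
\end{theorem}

\section{Spectral gap for weighted averaging operators}\label{Sect=Gap}

In this section we study random walks on a free group whose transition probabilities are read off from a finite set on which the group acts. We prove a spectral gap in congruence quotients that does not depend on this finite set, as long as the set is small compared with the quotient.

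\subsection{Convolution powers}
For a measure $\nu$ and a unitary representation $\sigma$ of a finite group we write $\sigma(\nu)=\sum_g\nu(g)\sigma(g)$.

\begin{proposition}\label{Prop=BG}
For every $\alpha\in(0,1]$ there is $\beta>0$ such that the following holds when $q$ is large enough in terms of $\alpha$. Let $\nu$ be a positive measure on $\SL_2(\FF_q)$ of mass at most $1$. Assume that $\nu(gH)\le q^{-\alpha}$ for all $g$ and all proper subgroups $H$. Then $\|\sigma(\nu)\|\le q^{-\beta}$ for every unitary representation $\sigma$ without non-zero invariant vectors.
\end{proposition}

\begin{proof}
We may take $\sigma$ irreducible. Adding a multiple of the uniform measure to $\nu$ does not change $\sigma(\nu)$. So we may assume that $\nu$ is a probability measure with $\nu(gH)\le2q^{-\alpha}$. Put $\check\nu(g)=\nu(g^{-1})$ and
\[
\zeta_0=\check\nu*\nu,\qquad \zeta_{j+1}=\zeta_j*\zeta_j .
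\]
Each $\zeta_j$ is symmetric and is an average of left translates of $\nu$. Hence
\begin{equation}\label{Eqn=Cosets}
\zeta_j(gH)\le2q^{-\alpha}
\end{equation}
for all $g$ and all proper subgroups $H$, including the trivial one.

Fix $\delta>0$ with $C\delta<\min(\alpha/2,\,1/6,\,\alpha\varepsilon_0/4)$. We claim that for large $q$ and all $j$,
\begin{equation}\label{Eqn=Flat}
\|\zeta_j\|_2^2>q^{-5/2}\quad\Longrightarrow\quad\|\zeta_{j+1}\|_2\le q^{-\delta}\|\zeta_j\|_2 .
\end{equation}
Otherwise Theorem \ref{Thm=BSG} gives a $q^{C\delta}$-approximate subgroup $P$ with $|P|\le q^{5/2+C\delta}$ and $\zeta_j(gP)\ge q^{-C\delta}$ for some $g$. By \eqref{Eqn=Cosets}, for large $q$ the set $P$ generates $\SL_2(\FF_q)$ and $|P|\ge q^{\alpha/2}$. Also
\[
|P^3|\le q^{2C\delta}|P|\le q^{5/2+3C\delta}<q^3-q .
\]
Theorem \ref{Thm=Product} then gives $c_0q^{\alpha\varepsilon_0/2}\le q^{2C\delta}$, which fails for large $q$. This proves \eqref{Eqn=Flat}.

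The norms $\|\zeta_j\|_2$ are non-increasing and at most $1$. So $\|\zeta_J\|_2^2\le q^{-5/2}$ for $J=\lceil5/(4\delta)\rceil$. Put $p=2^{J+2}$, so that $\sigma(\zeta_J)=|\sigma(\nu)|^{p/2}$. For large $q$ the Plancherel formula gives
\[
\|\sigma(\nu)\|^p\le\|\sigma(\nu)\|_{\cS_p}^p=\|\sigma(\zeta_J)\|_{\cS_2}^2
\le\frac{q^3}{\dim\sigma}\,\|\zeta_J\|_2^2\le\frac{q^{1/2}}{q-1}\le q^{-1/3}.
\]
We can take $\beta=1/(3p)$.
\end{proof}

\subsection{A free group and its congruence quotients}\label{Sect=Free}
Let $U_+$ and $U_-$ be the upper and lower unipotent subgroups of $\SL_2(\FF_2[t])$ with off-diagonal entry in $t\FF_2[t]$. Consider the sets of vectors $(x,y)\in\FF_2[t]^2$ with $\deg x<\deg y$ and with $\deg x>\deg y$. Non-trivial elements of $U_+$ map the first set into the second, and those of $U_-$ map the second into the first. By the ping-pong lemma $U_+$ and $U_-$ generate their free product. The kernel of $U_+*U_-\to U_+\times U_-$ is free of countably infinite rank.

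From now on $\Gamma$ denotes this kernel. We fix free generators $a_1,a_2,\dots$, write $|\cdot|$ for the word length and put $\Gamma_k=\langle a_1,\dots,a_k\rangle$. For each odd prime $m$ we choose an irreducible polynomial of degree $m$. Reduction modulo this polynomial defines
\[
\pi_m:\Gamma\to\SL_2(\FF_{2^m}).
\]
Let $D_k\ge1$ bound the degrees of the entries of $a_1^{\pm1},\dots,a_k^{\pm1}$. The entries of $\gamma\in\Gamma_k$ have degree at most $D_k|\gamma|$. Therefore
\begin{equation}\label{Eqn=Girth}
\pi_m(\gamma)\neq1\qquad\text{if }\gamma\in\Gamma_k\setminus\{e\}\text{ and }D_k|\gamma|<m .
\end{equation}

\begin{lemma}\label{Lem=Escape}
Let $R\ge1$ be an integer with $32D_kR<m$, and let $gH$ be a coset of a proper subgroup of $\SL_2(\FF_{2^m})$. There are at most $153R^2$ elements $\gamma\in\Gamma_k$ with $|\gamma|\le R$ and $\pi_m(\gamma)\in gH$.
\end{lemma}

\begin{proof}
A left translation maps the set in question into
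\[
\Sigma=\{\gamma\in\Gamma_k:|\gamma|\le2R,\ \pi_m(\gamma)\in H\}.
\]
Write $[\gamma,\gamma']=\gamma\gamma'\gamma^{-1}\gamma'^{-1}$. For $\gamma_1,\dots,\gamma_4\in\Sigma$ the element $[[\gamma_1,\gamma_2],[\gamma_3,\gamma_4]]$ has length at most $32R$. It lies in the kernel of $\pi_m$ because $H$ is metabelian, so it is trivial by \eqref{Eqn=Girth}. Thus the commutators of elements of $\Sigma$ commute pairwise, and so they lie in one cyclic subgroup. A cyclic subgroup of a free group has at most $2s+1$ elements of length at most $s$. Hence there are at most $16R+1$ such commutators.

We may assume that $\Sigma$ contains some $\gamma_0\ne e$. If $\gamma,\gamma'\in\Sigma$ and $[\gamma,\gamma_0]=[\gamma',\gamma_0]$, then $\gamma^{-1}\gamma'$ has length at most $4R$ and lies in the centralizer of $\gamma_0$, which is cyclic. So $|\Sigma|\le(16R+1)(8R+1)\le153R^2$.
\end{proof}

\subsection{Weights}

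\begin{definition}
Let $\Gamma_k$ act on a set $Y$ and let $L\ge1$ be an integer. A \emph{weight of range $L$} on $Y$ is a function $w:Y\times\Gamma_k\to[0,1]$ such that for all $y$ and $\gamma$,
\[
w(y,\gamma)=0\ \text{ if }|\gamma|>L,\qquad w(y,\gamma)=w(\gamma y,\gamma^{-1}),\qquad\sum_{\gamma'} w(y,\gamma')\le1 .
\]
For $y\in Y$ let $W_y$ be the symmetric matrix $W_y(g,h)=w(gy,hg^{-1})$, acting on $\ell_2(\Gamma_k)$. The \emph{spectral radius} of $w$ is $r(w)=\sup_y\|W_y\|$.
\end{definition}

A weight acts on functions on $Y$ by $(T_wf)(y)=\sum_\gamma w(y,\gamma)f(\gamma y)$. If $Y$ is finite and $\sigma$ is a unitary representation of $\Gamma_k$ on $\mathcal H$, we also define the self-adjoint operator
\[
(T_{w,\sigma}f)(y)=\sum_\gamma w(y,\gamma)\,\sigma(\gamma)^{-1}f(\gamma y),\qquad f\in\ell_2(Y)\otimes\mathcal H .
\]
If $\sigma$ is the permutation representation on a $\Gamma_k$-set $\Omega$, then $T_{w,\sigma}$ is the operator $T_w$ for the pullback of $w$ to $Y\times\Omega$.

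\begin{theorem}[Uniform spectral gap]\label{Thm=Gap}
Let $k,L\ge1$ and $0<r<1$. There are $\kappa<1$, $b>0$ and $m_0$, depending only on $k,L,r$, with the following property. Suppose that:
\begin{enumerate}
\item $m\ge m_0$ is an odd prime and $Y$ is a $\Gamma_k$-set with $|Y|\le2^{bm}$;
\item $w$ is a weight of range $L$ on $Y$ with $r(w)\le r$;
\item $\sigma$ is a unitary representation of $\SL_2(\FF_{2^m})$ without non-zero invariant vectors.
\end{enumerate}
Then $\|T_{w,\sigma\circ\pi_m}\|\le\kappa$.
\end{theorem}

\begin{proof}
Put $q=2^m$, $T=T_{w,\sigma\circ\pi_m}$ and $l=\lfloor m/(33D_kL)\rfloor$. Expanding the power gives
\[
(T^lf)(y)=\sum_{\gamma\in\Gamma_k}W_y^l(e,\gamma)\,\sigma(\pi_m(\gamma))^{-1}f(\gamma y).
\]
For $y,y'\in Y$ consider the measure
\[
\nu_{y,y'}=\sum_{\gamma:\ \gamma y=y'}W_y^l(e,\gamma)\,\delta_{\pi_m(\gamma)}
\]
on $\SL_2(\FF_q)$. Its mass is at most $1$, and the $(y,y')$ entry of $T^l$ is $\sigma(\nu_{y,y'})^*$.

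The number $W_y^l(e,\gamma)$ is at most $r^l$, and it vanishes if $|\gamma|>Ll$. By Lemma \ref{Lem=Escape}, every coset of a proper subgroup satisfies
\[
\nu_{y,y'}(gH)\le153(Ll)^2r^l .
\]
For large $m$ the right hand side is at most $q^{-\alpha}$, where $\alpha\in(0,1]$ depends only on $k,L,r$. Let $\beta$ be given by Proposition \ref{Prop=BG} and put $b=\beta/2$. For large $m$ we get
\[
\|T\|^l=\|T^l\|\le|Y|\max_{y,y'}\|\sigma(\nu_{y,y'})\|\le2^{-bm}.
\]
As $1\le l\le m$, the theorem holds with $\kappa=2^{-b}$.
\end{proof}

\section{Approximation of measurable weights}\label{Sect=Approx}

Changing a weight on a set of small measure can raise its spectral radius to $1$. In this section we show how to avoid this. We first recall the operator norm localization property of trees (cf.\ \cite{CTWY}). We regard $\Gamma_k$ as a tree with metric $d(g,h)=|hg^{-1}|$.

\begin{lemma}\label{Lem=Local}
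Let $N>L$ be integers. Let $W$ be a symmetric matrix over $\Gamma_k$ with non-negative entries, such that $W(g,h)=0$ if $d(g,h)>L$. Suppose that the compression of $W$ to each set of diameter at most $2N$ has norm at most $s$. Then $\|W\|\le sN/(N-L)$.
\end{lemma}

\begin{proof}
Fix an end of the tree, and let $C_g$ consist of the first $N$ vertices of the ray from $g$ to this end. If $d(g,h)\le L$ then $|C_g\cap C_h|\ge N-L$. The sets $F_u=\{g:u\in C_g\}$ have diameter at most $2N$, and each vertex lies in exactly $N$ of them. For finitely supported $f\ge0$ we obtain
\[
(N-L)\langle Wf,f\rangle\le\sum_u\langle W(1_{F_u}f),1_{F_u}f\rangle\le sN\|f\|_2^2 .
\]
Such $f$ suffice to compute the norm of a symmetric matrix with non-negative entries.
\end{proof}

\begin{proposition}\label{Prop=Approx}
Let $\Gamma_k$ act by homeomorphisms on a totally disconnected compact metrizable space $Z$, preserving a probability measure $\mu$. Let $w$ be a Borel weight of range $L$ on $Z$ that takes finitely many values, and let $r>r(w)$. For every $\eta>0$ there is a locally constant weight $w'$ of range $L$ with
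\[
r(w')\le r\qquad\text{and}\qquad\mu(\{x:w'(x,\cdot)\ne w(x,\cdot)\})<\eta .
\]
\end{proposition}

\begin{proof}
Choose $N>L$ with $r(w)N/(N-L)\le r$. Let $n_0$ be the number of elements of $\Gamma_k$ of length at most $2N$, and let $\eta_0>0$. Borel sets can be approximated in measure by clopen sets. So there is a locally constant map $x\mapsto v(x,\cdot)$ that takes values in the finite set $\{w(z,\cdot):z\in Z\}$ and agrees with $x\mapsto w(x,\cdot)$ outside a set of measure at most $\eta_0$.

Let $O$ be the set of $x\in Z$ for which there is some $z\in Z$ with
\begin{equation}\label{Eqn=Good}
v(gx,\cdot)=w(gz,\cdot)\qquad\text{whenever }|g|\le2N .
\end{equation}
Membership of $O$ depends only on the values of finitely many locally constant maps, so $O$ is clopen. Taking $z=x$ shows that $\mu(Z\setminus O)\le n_0\eta_0$. Put
\[
w'(x,\gamma)=1_O(x)\,v(x,\gamma)\,1_O(\gamma x).
\]
For $x\in O$, condition \eqref{Eqn=Good} gives $v(x,\gamma)=v(\gamma x,\gamma^{-1})$. Hence $w'$ is a locally constant weight of range $L$. It agrees with $w$ outside a set of measure at most $(1+n_0^2)\eta_0$, which is less than $\eta$ for small $\eta_0$.

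Now let $x\in Z$ and let $F\subseteq\Gamma_k$ have diameter at most $2N$. If $gx\notin O$ for all $g\in F$, then the compression of $W'_x$ to $F$ is zero. Otherwise choose $g_0\in F$ with $g_0x\in O$, and let $z$ satisfy \eqref{Eqn=Good} for the point $g_0x$. For $g,h\in F$ we have
\[
0\le W'_x(g,h)\le v(gx,hg^{-1})=w(gg_0^{-1}z,hg^{-1})=W_{g_0^{-1}z}(g,h).
\]
So the compression has norm at most $r(w)$. Lemma \ref{Lem=Local} gives $\|W'_x\|\le r$.
\end{proof}

\section{Inner amenable groups with solid factors}\label{Sect=Groups}

We now define the groups and prove the properties (1)--(4) of Theorem \ref{Thm=Main}.

\subsection{The construction}
Fix odd primes $m_1<m_2<\cdots$ with $m_n\ge n(m_1+\dots+m_{n-1})$. Put $q_n=2^{m_n}$ and $V_n=\FF_{q_n}^2$. Then
\begin{equation}\label{Eqn=Sparse}
|V_1|\cdots|V_{n-1}|\le2^{2m_n/n}.
\end{equation}
For an infinite set $I\subseteq\NN=\{1,2,\dots\}$ define
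\[
A_I=\bigoplus_{n\in I}V_n,\qquad A_{I,k}=\bigoplus_{n\in I,\ n\le k}V_n .
\]
If $A_{I,k}$ is non-zero, it is isomorphic to the additive group of a finite field. It therefore has an automorphism that permutes its non-zero elements in a single cycle. We let $a_k$ act on $A_{I,k}$ by such an automorphism, and on each summand $V_n$ with $n>k$ by the matrix $\pi_{m_n}(a_k)$. As $\Gamma$ is free, this defines an action on $A_I$. Put
\[
G_I=A_I\rtimes\Gamma .
\]
Note that $\Gamma_k$ preserves $A_{I,k}$ and acts on each summand $V_n$ with $n>k$ through $\pi_{m_n}$.

Let $X=\widehat{A_I}$ with Haar measure $\mu$, so that $\cL(G_I)=L_\infty(X)\rtimes\Gamma$. For $N\ge k$ we have a decomposition of $\Gamma_k$-spaces
\[
X=\widehat{A_{I,N}}\times\prod_{n\in I,\ n>N}\widehat{V_n}.
\]
We write $x_n$ for the coordinate of $x$ in $\widehat{V_n}$, and $\Omega_n$ for the set of non-trivial characters of $V_n$. The determinant pairing, composed with a non-trivial character of $\FF_{q_n}$, identifies $\widehat{V_n}$ equivariantly with $V_n$. So $\SL_2(\FF_{q_n})$ acts faithfully and transitively on $\Omega_n$. Its representation $\sigma_n$ on the space $\ell_2^0(\Omega_n)$ of functions with sum zero has no non-zero invariant vectors.

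\begin{proposition}\label{Prop=Group}
The group $G_I$ is non-amenable, icc and inner amenable. Its finitely generated subgroups are virtually free. The action $\Gamma\acts X$ is essentially free, so $\cL(A_I)$ is a Cartan subalgebra of $\cL(G_I)$.
\end{proposition}

\begin{proof}
The quotient $\Gamma$ is non-amenable and icc. Hence $G_I$ is non-amenable and the elements outside $A_I$ have infinite conjugacy classes. By construction $A_I\setminus\{0\}$ is a single conjugacy class. So $G_I$ is icc.

The group $G_I$ is the increasing union of the virtually free groups $A_{I,k}\rtimes\Gamma_k$. The uniform probability measure on $A_{I,k}\setminus\{0\}$ is invariant under conjugation by the $k$-th of these groups. A weak-$*$ cluster point of these measures is a conjugation invariant mean on $G_I\setminus\{e\}$.

Let $\gamma\in\Gamma_k\setminus\{e\}$. By \eqref{Eqn=Girth}, for all large $n\in I$ the element $\gamma$ acts on $\widehat{V_n}$ by a non-trivial automorphism. It then fixes at most half of $\widehat{V_n}$. So its fixed points in $X$ form a null set.
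\end{proof}

\subsection{Solid ergodicity}
The following is the precise form of Theorem \ref{Thm=IntroErgodic}.

\begin{theorem}\label{Thm=Ergodic}
For every infinite $I\subseteq\NN$ the action $\Gamma\acts(X,\mu)$ is solidly ergodic.
\end{theorem}

\begin{proof}
Let $\theta:X\to[0,1]$ be a Borel map with non-atomic distribution, and suppose that $\cR_\theta$ is not hyperfinite.

\emph{Step 1: a weight of spectral radius less than one.} Define a graph $\cG_k$ on the free part of $X$ by joining $x$ to $\gamma x$ if $\gamma\in\Gamma_k$, $0<|\gamma|\le k$ and $\theta(\gamma x)=\theta(x)$. The connectedness relations of these graphs increase to $\cR_\theta$. So we can fix $k$ for which the relation is not hyperfinite. Let $E$ and $\varepsilon$ be given by Theorem \ref{Thm=Kai} for $\cG_k$.

For $N\ge k$ the compact set
\[
Z=\widehat{A_{I,N}}\times\prod_{n\in I,\ n>N}\Omega_n
\]
is $\Gamma_k$-invariant and has measure at least $1-\sum_{n>N}q_n^{-2}$. Fix $N$ such that $\mu(E\cap Z)>0$, and replace $E$ by $E\cap Z$. Since $Z$ is invariant, the conclusion of Theorem \ref{Thm=Kai} still holds. Let $\mu_Z$ be the normalized restriction of $\mu$ to $Z$. It is the product of the uniform measures.

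Let $d$ be the number of elements of $\Gamma_k$ of length at most $k$. For $x\in Z$ and $\gamma\in\Gamma_k\setminus\{e\}$, put $w(x,\gamma)=1/d$ if $x$ and $\gamma x$ lie in $E$ and are adjacent in $\cG_k$. Put $w(x,\gamma)=0$ otherwise. Finally put
\[
w(x,e)=1_E(x)-\sum_{\gamma\neq e}w(x,\gamma).
\]
This is a Borel weight of range $k$ on $Z$ with finitely many values.

If $\Gamma_kx$ does not meet $E$ then $W_x=0$. Otherwise the orbit is free, and $W_x$ is the direct sum of a zero operator and $1-\Delta/d$. Here $\Delta$ is the Laplacian of the graph induced by $\cG_k$ on $E\cap\Gamma_kx$. Cheeger's inequality gives $\Delta\ge\varepsilon^2/(2d)$. Since $W_x$ has non-negative entries, it follows that
\[
r(w)\le1-\frac{\varepsilon^2}{2d^2}<1 .
\]
Fix $r$ with $r(w)<r<1$. Let $\kappa$, $b$ and $m_0$ be the constants of Theorem \ref{Thm=Gap} for $k$, $L=k$ and $r$.

\emph{Step 2: the essential norm of an approximation.} Choose $\eta>0$ with
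\begin{equation}\label{Eqn=Eta}
2\sqrt\eta<(1-\kappa)\,\mu_Z(E)^{1/2}.
\end{equation}
Let $w'$ be given by Proposition \ref{Prop=Approx} for $(Z,\mu_Z)$, $w$, $r$ and $\eta$. For $n\in I$ with $n>N$ put
\[
Y_n=\widehat{A_{I,N}}\times\prod_{j\in I,\ N<j<n}\Omega_j .
\]
Up to the normalization of the counting measures, there is an orthogonal decomposition into finite dimensional spaces
\[
L_2(Z,\mu_Z)=\ell_2(\widehat{A_{I,N}})\oplus\bigoplus_{n\in I,\ n>N}\ell_2(Y_n)\otimes\ell_2^0(\Omega_n).
\]
The weight $w'$ depends on finitely many coordinates. So for large $n$ it is the pullback of a weight on $Y_n$ with the same range and spectral radius. Then $T_{w'}$ preserves the $n$-th summand and acts there as $T_{w',\sigma_n\circ\pi_{m_n}}$. For large $n$ we also have $m_n\ge m_0$ and, by \eqref{Eqn=Sparse}, $|Y_n|\le2^{bm_n}$. By Theorem \ref{Thm=Gap}, the operator $T_{w'}$ has norm at most $\kappa$ on a closed subspace of finite codimension. Consequently
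\begin{equation}\label{Eqn=Essential}
\limsup_j\|T_{w'}f_j\|_2\le\kappa\limsup_j\|f_j\|_2
\end{equation}
for every weakly null sequence $(f_j)$ in $L_2(Z,\mu_Z)$.

\emph{Step 3: invariant functions.} As $\theta_*\mu$ has no atoms, $L_2([0,1],\theta_*\mu)$ contains an orthonormal sequence of Borel functions $h_j$ with values in $\{-1,1\}$. The functions $f_j=1_E\cdot(h_j\circ\theta)$ tend weakly to $0$ in $L_2(Z,\mu_Z)$ and have norm $\mu_Z(E)^{1/2}$. Since $\theta$ is constant along the edges of $\cG_k$, we have $T_wf_j=f_j$.

The function $(T_w-T_{w'})f_j$ is bounded by $2$ and vanishes outside a set of measure less than $\eta$. So \eqref{Eqn=Essential} gives
\[
\mu_Z(E)^{1/2}\le\kappa\,\mu_Z(E)^{1/2}+2\sqrt\eta .
\]
This contradicts \eqref{Eqn=Eta}.
\end{proof}

\subsection{Solidity}

\begin{theorem}\label{Thm=Solid}
For every infinite $I\subseteq\NN$ the factor $\cL(G_I)$ is solid.
\end{theorem}

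\begin{proof}
Put $B=L_\infty(X)$ and $M=B\rtimes\Gamma$. Suppose that $Q\subseteq M$ is diffuse and that $\cN=Q'\cap M$ is not amenable. Passing to a diffuse abelian subalgebra of $Q$ only enlarges $\cN$, so we may take $Q$ abelian. Choose a non-zero central projection $z\in\cN$ such that $\cN z$ has no amenable direct summand.

The relative commutant of $Qz$ in $zMz$ is $\cN z$. By Theorem \ref{Thm=PV} there are projections $p\in Qz$ and $f\in B$, a unital normal $*$-homomorphism $\varphi:Qp\to Bf$ and a non-zero partial isometry $v\in pMf$ with $xv=v\varphi(x)$ for $x\in Qp$. Then $vv^*\in\cN z$. Since $Qp$ is central in $\cN$, the algebra $v^*\cN v\subseteq fMf$ commutes with
\[
Q_0=\varphi(Qp)\oplus B(1-f).
\]
The algebra $\varphi(Qp)$ is isomorphic to a direct summand of $Q$, so $Q_0$ is a diffuse subalgebra of $B$. By Theorem \ref{Thm=Ergodic}, $Q_0'\cap M$ is amenable. Hence $vv^*\cN vv^*\cong v^*\cN v$ is a non-zero amenable corner of $\cN z$. This contradicts the choice of $z$.
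\end{proof}

\section{Non-isomorphism and proofs of the main results}\label{Sect=NonIso}

In this section we vary $I$. We use a separability argument of the kind familiar from the work of Connes, Popa and Hjorth (see \cite{Hjorth}), with Theorem \ref{Thm=Gap} in the role of property (T). Put $S=\{a_1^{\pm1},a_2^{\pm1}\}$, and write $u_g$ for the canonical unitaries in a group factor.

\begin{lemma}\label{Lem=Disjoint}
There are $\kappa_1<1$ and $n_1\ge3$ with the following property. For every infinite $J\subseteq\NN$ and every $n\ge n_1$ with $n\notin J$, the operator
\[
\frac14\sum_{s\in S}\Ad(u_s)\otimes\sigma_n(\pi_{m_n}(s))
\]
on $\ell_2(G_J)\otimes\ell_2^0(\Omega_n)$ has norm at most $\kappa_1$.
\end{lemma}

\begin{proof}
The conjugation action of $\Gamma_2$ on $G_J\setminus A_J$ has cyclic stabilizers. So the representation on $\ell_2(G_J\setminus A_J)\otimes\ell_2^0(\Omega_n)$ is weakly contained in the regular representation of $\Gamma_2$. On this subspace the norm is at most $\sqrt3/2$, the spectral radius of the simple random walk.

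The space $\ell_2(A_J)$ is the closed union of the $\Gamma_2$-invariant subspaces
\[
\ell_2(A_{J,2})\otimes\bigotimes_{j\in J,\ 2<j\le N}\ell_2(V_j),\qquad N>n .
\]
Split each $\ell_2(V_j)$ into its $\SL_2(\FF_{q_j})$-invariant vectors and their orthogonal complement $\mathcal H_j$, and then tensor with $\mathcal H_n:=\ell_2^0(\Omega_n)$. This gives an orthogonal sum of invariant subspaces. In one such summand, let $i\ge n$ be the largest index for which $\mathcal H_i$ occurs as a tensor factor.

The group $\Gamma_2$ acts trivially on the factors with index larger than $i$. So the summand is contained in a multiple of $\ell_2(Y)\otimes\mathcal H_i$, where $Y=A_{J,i-1}$ if $i=n$ and $Y=A_{J,i-1}\times\Omega_n$ if $i>n$. As $n\notin J$, inequality \eqref{Eqn=Sparse} gives $|Y|\le2^{2m_i/i}$ in both cases.

Apply Theorem \ref{Thm=Gap} with $k=2$, $L=1$, $r=\sqrt3/2$ and $w(y,\gamma)=\frac14 1_S(\gamma)$. The lemma follows with $\kappa_1=\max(\kappa,\sqrt3/2)$ and any $n_1\ge\max(3,2/b)$ such that $m_{n_1}\ge m_0$.
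\end{proof}

\begin{proposition}\label{Prop=Separated}
Let $I,J\subseteq\NN$ be infinite sets such that $I\setminus J$ is infinite. Every $*$-isomorphism $\Phi:\cL(G_I)\to\cL(G_J)$ satisfies
\[
\max_{s\in S}\|\Phi(u_s)-u_s\|_2\ge\frac{1-\kappa_1}{4}.
\]
\end{proposition}

\begin{proof}
Choose $n\in I\setminus J$ with $n\ge n_1$. For $\omega\in\Omega_n$ let $p_\omega$ be the image under $\Phi$ of the indicator function of $\{x\in\widehat{A_I}:x_n=\omega\}$. These are orthogonal projections of trace $q_n^{-2}$. With $U_s=\Phi(u_s)$ we have $U_sp_\omega U_s^*=p_{s\omega}$. Put
\[
\xi=\sum_{\omega\in\Omega_n}p_\omega\otimes\delta_\omega\in\ell_2(G_J)\otimes\ell_2(\Omega_n).
\]
Let $s\in S$ act on this space by $\Ad(u_s)$ on the first leg and by permutation on the second. Since $\sum_\omega\|(u_s-U_s)p_\omega\|_2^2\le\|u_s-U_s\|_2^2$, we get
\[
\|s\xi-\xi\|=\Big(\sum_\omega\|u_sp_\omega u_s^*-U_sp_\omega U_s^*\|_2^2\Big)^{1/2}\le2\|u_s-U_s\|_2 .
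\]
The same bound holds for the projection $\xi_0$ of $\xi$ onto $\ell_2(G_J)\otimes\ell_2^0(\Omega_n)$. Moreover $\|\xi_0\|^2=1-2q_n^{-2}\ge1/4$. By Lemma \ref{Lem=Disjoint},
\[
\frac{1-\kappa_1}{2}\le\max_{s\in S}\|s\xi_0-\xi_0\|\le2\max_{s\in S}\|u_s-U_s\|_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=Main}]
Each $G_I$ has the required properties by Proposition \ref{Prop=Group} and Theorem \ref{Thm=Solid}. Let $I$ range over a family of continuum many infinite subsets of $\NN$ with pairwise finite intersections. Fix a II$_1$ factor $M$ with separable predual. For each $I$ in the family with $\cL(G_I)\cong M$ choose an isomorphism $\Phi_I:\cL(G_I)\to M$. By Proposition \ref{Prop=Separated} the tuples $(\Phi_I(u_s))_{s\in S}$ are uniformly separated in the separable space $L_2(M)^S$. So each isomorphism class occurs at most countably often, and there are continuum many classes.
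\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor=Main}]
Virtually free groups are exact, have the Haagerup property and are weakly amenable with constant $1$. These properties pass to increasing unions (see \cite{BO}). A non-amenable II$_1$ factor with a Cartan subalgebra is not strongly solid. Inner amenable icc groups are not properly proximal by \cite[Proposition 4.11]{BIP}.

Finally, $G$ is icc and inner amenable, so $\ell_2(G)$ contains a weakly null sequence of unit vectors that is asymptotically invariant under conjugation. Hence $\sum_{g\in F}\lambda(g)\rho(g)$ has essential norm $|F|$ for every finite $F\subseteq G$. By Fell absorption and non-amenability, $\|\sum_{g\in F}\lambda(g)\otimes\rho(g)\|_{\min}<|F|$ for some $F$. So the Akemann--Ostrand property fails.
\end{proof}

\section{Open problems}\label{Sect=Problems}

Our construction does not decide the following two questions.

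\begin{problem}
Is there a finitely generated, non-amenable, inner amenable icc group with a solid factor? We use infinitely many generators to make the conjugacy classes in $A_I$ infinite while each finitely generated subgroup of $\Gamma$ has finite orbits on $A_I$.
\end{problem}

\begin{problem}
Can the factor of a non-amenable, inner amenable icc group be strongly solid? In our examples the invariant mean is supported on an infinite abelian normal subgroup, and such a subgroup excludes strong solidity.
\end{problem}

\end{document}
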